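# $S_3$-covers without small Cohen–Macaulay modules

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

Let $S$ be a complete regular local ring containing $\mathbb C$ and let $G$ be a finite group. By a *$G$-extension* of $S$ we mean the integral closure $R$ of $S$ in a Galois extension of its fraction field with group $G$. The map $\operatorname{Spec}R\to\operatorname{Spec}S$ is a ramified $G$-cover in the sense of Tonini [To] exactly when $R$ is free over $S$.

For abelian $G$ this always happens, by a theorem of Roberts [Ro]. This is why the building data of Pardini [Pa] describe all normal abelian covers of a smooth variety. The descriptions of triple covers [Mi] and of $S_3$-covers [To] have to assume flatness, which can fail from dimension three on.

The classical substitute for flatness is a *small Cohen–Macaulay module*, that is, a nonzero finitely generated $R$-module which is free over $S$. Any finite flat cover dominating $\operatorname{Spec}R$ provides one. Hochster [Ho] conjectured that such modules always exist, and a three-dimensional counterexample was given in September 2026 in [OA]. Passing to its Galois closure shows that the conjecture fails for some group. The question is then how far beyond abelian groups it survives.

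We show that it fails for the smallest non-abelian group.

**Theorem A.** *There is an $S_3$-extension $R$ of $\mathbb C[[x,y,z]]$, with an isolated singularity, which has no small Cohen–Macaulay module.*

Both the order of the group and the dimension are as small as possible. The ring $R$ has multiplicity at most $6$. It defines a regular $S_3$-cover of the punctured spectrum, yet no finite flat cover of the whole spectrum dominates it, whatever its degree.

**Theorem B.** *Let $G$ be a finite group in which some element of order $3$ is conjugate to its inverse. Then $\mathbb C[[x_1,\dots,x_5]]$ has a $G$-extension with no small Cohen–Macaulay module.*

This applies to every group containing $S_3$, such as $S_n$ for $n\ge3$ and $A_n$ for $n\geq5$. We do not settle the remaining non-abelian groups, nor the case of non-Galois cubic extensions. The rest of this introduction describes the sections in order.

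### 1.1. Small Cohen–Macaulay modules and signature.

Section 2 attaches a number $K^2-8\chi$ to the exceptional surface of the normalized blow-up of $R$. If $R$ has a small Cohen–Macaulay module, this number is at most twice the degree of the extension (Theorem 2.1).

Bogomolov's inequality is known to give restrictions of this kind on smooth surfaces, for instance for Ulrich bundles (see [Be]). No novelty is claimed for cones over smooth surfaces. What we need is a version in which the exceptional surface may be non-normal at finitely many points, and in which these points raise the invariant.

### 1.2. Invariants of $S_3$-covers.

Section 3 adapts Tonini's computation of the invariants of a regular $S_3$-cover to this situation. If the branch surface has multiplicity $d$ and its cuspidal curve has multiplicity $\kappa$, then
$$K^2-8\chi=6-\tfrac32d^2+\tfrac{16}3\kappa .$$
So we need $\kappa/d^2$ to exceed $9/32$. The nine-cuspidal sextic and its general pullbacks only reach $1/4$.

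### 1.3. Coloured curves and the examples.

Section 4 gains the missing cusps. We pull the sextic back so that the preimages of two cusps are concentrated in a few very singular points. We then deform these points in a different way, which produces more cusps.

Kummer pullbacks of this sextic were used by Hirano [Hi], and replacing a singular point by an affine curve is the principle of patchworking (see [Sh]). Here the local deformations need not come from a deformation of the plane curve. In Section 5 we realize them by terms of high order in a power series in three variables, and deduce Theorems A and B.

### 1.4. Notation.

The letter $k$ denotes an algebraically closed field of characteristic zero. We write $\ell$ for length and $h^i=\ell(H^i)$. The phrase *off a finite set* means outside finitely many closed points. A *cusp* is always an ordinary cusp.

## 2. Small Cohen–Macaulay modules and signature.

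Let $S=k[[x,y,z]]$ and let $R\supseteq S$ be a normal domain, finite of degree $e$ over $S$. Let $Y$ be the blow-up of the closed point of $\operatorname{Spec}S$, with exceptional divisor $P\simeq\mathbb P^2$. Let $f\colon X\to Y$ be the normalization of $Y$ in the fraction field of $R$. Set
$$D=f^*P,\qquad \mathcal O_X(1)=\mathcal O_X(-D).$$
Throughout this section we assume:

$(*)$ *The scheme $D$ is integral, and both $X$ and $D$ are regular off a finite set.*

For a coherent sheaf $\mathcal G$ on $X$ put
$$\chi_D(\mathcal G)=\chi(\mathcal G\otimes\mathcal O_D)-\chi(\mathcal{T}or_1(\mathcal G,\mathcal O_D)).$$
This function is additive and vanishes on sheaves of finite length. Hence it takes the same value on sheaves which are isomorphic off a finite set. A reflexive sheaf $\mathcal G$ is locally free off a finite set. Its restriction to $D$ is torsion free, and $\chi_D(\mathcal G)=\chi(\mathcal G|_D)$.

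Let $\pi\colon X'\to X$ be a projective resolution which is an isomorphism off a finite set of $X$. The divisor $D'=\pi^*D$ is a projective local complete intersection surface over $k$, with canonical class $K=c_1(\omega_{X'/S}(D'))$. All intersection numbers below are computed on $D'$. We write $H$ for the class of $\mathcal O(1)$, so that $H^2=e$.

For a vector bundle $V$ on $X'$, the higher direct images of $V$ have finite length. The projection formula and Riemann–Roch [Fu, §18.3] therefore give
$$\chi_D(\pi_*V)=\chi(V|_{D'})=\operatorname{ch}_2(V)-\tfrac12c_1(V)K+\operatorname{rk}V\cdot\chi(\mathcal O_D).\tag{1}$$
Applied to line bundles, this shows that their intersection numbers depend only on their restrictions off a finite set of $X$. In particular $K^2$ does not depend on $\pi$.

**Theorem 2.1.** *If $R$ has a small Cohen–Macaulay module, then $K^2-8\chi(\mathcal O_D)\le 2e$.*

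The proof needs three lemmas. The first, a relative of Narita's inequality $e_2\geq0$ [Na], is the only place where freeness is used.

**Lemma 2.2.** *If $\mathcal N$ is a reflexive sheaf on $Y$ which is free on $Y\setminus P$, then $\chi(\mathcal N|_P)\ge0$.*

*Proof.* The $S$-module $M=H^0(Y\setminus P,\mathcal N)$ is free. For $j=0,1$ put $\mathcal N_j=\mathcal N(-jP)$ and
$$\lambda_j=\ell\big(M/H^0(\mathcal N_j)\big)+h^1(\mathcal N_j)-h^2(\mathcal N_j).$$
These lengths are finite. The sequence $0\to\mathcal N_1\to\mathcal N_0\to\mathcal N|_P\to0$ gives $\chi(\mathcal N|_P)=\lambda_1-\lambda_0$.

Let $Y_x$ be the strict transform of $\{x=0\}$ and put $\mathcal N'=\mathcal N_1|_{Y_x}$. There is a second exact sequence
$$0\to\mathcal N_0\xrightarrow{\ x\ }\mathcal N_1\to\mathcal N'\to0 .$$
The sheaf $\mathcal N'$ is torsion free on $Y_x$. Since $M$ is free, the module of sections of $\mathcal N'$ on $Y_x\setminus P$ is $M/xM$. Thus $H^0(\mathcal N')\subseteq M/xM$. Also $H^2(\mathcal N')=0$, because the fibres of $Y_x\to\operatorname{Spec}S$ have dimension at most one.

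Comparing the long exact sequence with $0\to M\xrightarrow{x}M\to M/xM\to0$, we obtain
$$\lambda_1-\lambda_0=\ell\big((M/xM)/H^0(\mathcal N')\big)+h^1(\mathcal N')\ge0.\qquad\square$$

For a torsion free sheaf $F$ on $D$, let $\mu(F)$ be its degree on the preimage of a general line of $P$, divided by $e\operatorname{rk}F$. Then $\mu(F(1))=\mu(F)+1$. Semistability refers to this slope.

**Lemma 2.3.** *There are constants $\mu_0$ and $c_0$, depending only on $D$, such that every semistable torsion free sheaf $F$ on $D$ satisfies*
$$\chi(F)\le\operatorname{rk}F\cdot\Big(\frac e2\big(\mu(F)-\mu_0\big)^2+c_0\Big).$$

*Proof.* Let $\nu\colon\widetilde D\to D$ be a resolution which is an isomorphism off a finite set. Put $r=\operatorname{rk}F$ and $F'=(\nu^*F)^{\vee\vee}$. The map $F\to\nu_*F'$ is injective with cokernel of finite length, so
$$\chi(F)\le\chi(F')+\ell(R^1\nu_*F').$$

Work over the local ring of a closed point of $D$. There $F'$ is generated by global sections at the generic points of the exceptional curves. Hence $r$ general sections give an injection $\mathcal O^r\to F'$ whose cokernel has support finite over $D$. It follows that
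$$\ell(R^1\nu_*F')\le r\,\ell(R^1\nu_*\mathcal O_{\widetilde D}).$$

The bundle $F'$ is semistable for the nef and big class $\nu^*H$. It therefore satisfies Bogomolov's inequality [HL, Theorem 7.3.3], and Riemann–Roch gives
$$\frac{\chi(F')}r\le\frac12\Big(\frac{c_1(F')}r-\frac{K_{\widetilde D}}2\Big)^2+\chi(\mathcal O_{\widetilde D})-\frac{K_{\widetilde D}^2}8 .$$
By the Hodge index theorem the square is at most $e(\mu(F)-\mu_0)^2$, where $\mu_0=K_{\widetilde D}\cdot\nu^*H/2e$. $\square$

The last lemma is Langton's procedure [La], in the form used by Chen and Sun [CS].

**Lemma 2.4.** *A nonzero reflexive sheaf on $X\setminus D$ has a reflexive extension $\mathcal M$ to $X$ such that the Harder–Narasimhan slopes of $\mathcal M|_D$ satisfy $\mu_{\max}-\mu_{\min}<1$.*

*Proof.* Take any reflexive extension $\mathcal M$ and suppose that $\mu_{\max}-\mu_{\min}\ge1$. Write
$$0\to F'\to\mathcal M|_D\to F''\to0,$$
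where $F''$ is the last Harder–Narasimhan quotient. The kernel $\mathcal M'$ of $\mathcal M\to F''$ is another reflexive extension, and there is an exact sequence
$$0\to F''(1)\to\mathcal M'|_D\to F'\to0 .$$
Passing to $\mathcal M'$ therefore does not increase $\mu_{\max}$, and it strictly increases $\mu_{\min}$. If $r$ is the rank, all these slopes lie in $\frac1{e\,r!}\mathbb Z$. So the process stops. $\square$

*Proof of Theorem 2.1.* Let $M$ be a small Cohen–Macaulay module, of rank $r$ over $R$. It defines a reflexive sheaf on $X\setminus D$, which is the punctured spectrum of $R$. Extend it to $\mathcal M$ as in Lemma 2.4 and put $F=\mathcal M|_D$. Lemma 2.2, applied to $f_*\mathcal M(j)$, gives
$$\chi(F(j))\ge0\quad\text{for all }j\in\mathbb Z.\tag2$$

Choose $\pi$ so that $V=\pi^*\mathcal M/\text{torsion}$ is locally free. Put $c=c_1(V)/r$ and $v=\operatorname{ch}_2(V)/r-c^2/2$. Formula (1) reads
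$$\frac{\chi(F(j))}r=\frac12\Big(c+jH-\frac K2\Big)^2+v+\chi(\mathcal O_D)-\frac{K^2}8 .\tag3$$
We bound the first two terms on the right. In both cases tensor powers remove the unknown constants of Lemma 2.3.

Let $L$ be a line bundle on $X'$. The restriction of $(\pi_*L^n)^{\vee\vee}$ to $D$ has rank one, so it is semistable. Its slope is $n\mu(L)$, where $\mu(L)$ denotes the slope for $n=1$. By (1) its Euler characteristic is $n^2L^2/2+O(n)$. Letting $n\to\infty$ in Lemma 2.3 gives
$$L^2\le e\,\mu(L)^2.$$
The same inequality follows for $\mathbb Q$-line bundles. Choose $j$ so that $c+jH-K/2$ has slope in $[-\frac12,\frac12]$. The first term on the right of (3) is then at most $e/8$.

Next let $F_n$ be the restriction to $D$ of the reflexive hull of $\pi_*\big((V\otimes V^\vee)^{\otimes n}\big)$. By (1),
$$\chi(F_n)/r^{2n}=2nv+\chi(\mathcal O_D).$$
Off a finite set, $F_n$ is $(F\otimes F^\vee)^{\otimes n}$. So it has a filtration whose quotients are torsion free and agree, off a finite set, with the tensor products of $n$ Harder–Narasimhan factors of $F$ and $n$ duals of such factors. These quotients are semistable by [HL, Theorem 3.1.4], applied on the normalization of $D$.

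Weight each slope by the rank of its factor. The slopes of $F$ lie in an interval of length one, so their variance is at most $1/4$. The slopes of the quotients of $F_n$ therefore have mean $0$ and variance at most $n/2$. Summing Lemma 2.3 over these quotients gives
$$2nv+\chi(\mathcal O_D)\le\frac e2\Big(\frac n2+\mu_0^2\Big)+c_0 .$$
Hence $v\le e/8$. Now (2) and (3) yield $0\le e/4+\chi(\mathcal O_D)-K^2/8$. $\square$

## 3. Invariants of $S_3$-covers.

Keep the notation of Section 2 and let $R$ be an $S_3$-extension satisfying $(*)$. Let $\mathcal B\subset Y$ be the reduced branch divisor of $f$. It does not contain $P$, because $D$ is reduced. Assume that the inertia groups along all components of $\mathcal B$ have order $2$.

Off a finite set, both $X$ and $Y$ are regular. There the inertia groups are generated by reflections, so they have order $1$, $2$ or $6$. Let $\Sigma$ be the closure of the locus where they have order $6$. It has pure codimension two. No component of it lies in $P$, since the inertia groups of $D\to P$ in codimension one are cyclic. Put
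$$d=\deg(\mathcal B|_P),\qquad\kappa=\ell(\mathcal O_{\Sigma\cap P}).$$

**Proposition 3.1.** *We have $K^2-8\chi(\mathcal O_D)=6-\frac32d^2+\frac{16}3\kappa$.*

*Proof.* We follow [To, §5.4.4], working off a finite set. The Hurwitz formula gives $K=(d/2-3)H$, so $K^2=6(d/2-3)^2$.

Decompose $f_*\mathcal O_X=\mathcal O\oplus\mathcal L\oplus\mathcal F\oplus\mathcal F$. Here $\mathcal O\oplus\mathcal L$ is the quadratic subcover, and $\mathcal F$ is the trace zero part of a cubic subcover. Both subcovers have discriminant $\mathcal B$, so $\mathcal L\simeq\det\mathcal F\simeq\mathcal O(-d/2)$.

Let $\beta\colon\operatorname{Sym}^2\mathcal F\to\mathcal F$ be multiplication followed by projection. Étale locally the cubic subcover is $w^3+aw+b=0$, where $(a,b)$ is the ideal of $\Sigma$. In the basis $w_1=w$, $w_2=w^2+2a/3$ we have
$$\beta(w_1^2)=w_2,\qquad\beta(w_1w_2)=-\tfrac a3w_1,\qquad\beta(w_2^2)=-bw_1+\tfrac a3w_2 .$$
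So the cokernel $\mathcal Q$ of $\beta$ is an invertible sheaf on $\Sigma$. The kernel is reflexive of rank one and is identified by taking determinants. Thus, off a finite set, there is an exact sequence
$$0\to(\det\mathcal F)^2\to\operatorname{Sym}^2\mathcal F\to\mathcal F\to\mathcal Q\to0 .$$

Apply $\chi_P$, using (1) for the trivial extension $R=S$. Write $c_1,c_2$ for the Chern classes of $\mathcal F$ on a modification of $Y$ where it becomes locally free. The ranks and first Chern classes cancel, and we are left with
$$\kappa=\tfrac12(c_1^2-2c_2)-\tfrac12(5c_1^2-8c_2)+2c_1^2=3c_2 .$$
Another application of (1) gives
$$\chi(\mathcal O_D)=1+\chi_P(\mathcal L)+2\chi_P(\mathcal F)=6+\tfrac38d^2-\tfrac94d-\tfrac23\kappa .$$
The formula follows. $\square$

## 4. Coloured curves.

In this section we work with complex manifolds.

**Definition 4.1.** A *colouring* of a reduced divisor is a three-sheeted topological covering of its complement, whose monodromy around each component is a transposition. A coloured curve on a surface is *regular* if all its singular points are cusps with local monodromy group $S_3$.

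Near such a cusp the covering is $w^3+aw+b=0$, for suitable coordinates $a,b$. Hence the normal $S_3$-cover associated with a regular coloured curve is smooth.

**Definition 4.2.** Let $C=\{g=0\}$ be a germ of coloured curve at $p\in\mathbb C^2$. A *deformation* of it is a holomorphic family $g_t$ with $g_0=g$, together with a colouring of the surface germ $\{g_t=0\}\subset(\mathbb C^2\times\mathbb C,(p,0))$ which restricts to the given one at $t=0$.

The curves $C_t$ are always considered in a Milnor ball of $C$, for small $t\neq0$. The germ *yields $\kappa$ cusps* if it has a deformation in which $C_t$ is regular with exactly $\kappa$ cusps.

The aim of the section is the following statement.

**Theorem 4.3.** *There is a coloured curve of degree $216$ in $\mathbb P^2$, with monodromy group $S_3$, whose singular points yield $13176$ cusps in total.*

We begin with three general lemmas. For versal deformations and the Tjurina number $\tau$ we refer to [GLS].

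**Lemma 4.4.** *Let $\{g=0\}$ be a coloured curve in an open subset of $\mathbb C^2$. Suppose its singular points $p_1,\dots,p_l$ yield $\kappa_1,\dots,\kappa_l$ cusps, and let $N\geq\sum\tau(p_i)$. Then there is a holomorphic family $Q_t$ of polynomials of degree at most $N$, with $Q_0=0$, such that at each $p_i$ the family $g+Q_t$ underlies a deformation exhibiting $\kappa_i$ cusps.*

*Proof.* The space $\mathrm{Pol}_N$ of these polynomials surjects onto the sum of the Tjurina algebras. So the family $g+Q$ induces a submersion from $(\mathrm{Pol}_N,0)$ to the product of the miniversal deformation spaces. Lift the arc defined by the given deformations.

At each $p_i$, the resulting family differs from the given one by a unit and by a change of coordinates which is the identity for $t=0$. This change of coordinates transports the colouring. $\square$

**Lemma 4.5.** *Suppose a coloured germ $C$ has a deformation $g_s$ such that, for all small $s\ne0$, the singular points of $C_s$ yield $\kappa$ cusps in total. Then $C$ yields $\kappa$ cusps.*

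*Proof.* Fix a Milnor ball $U$ and put $N=\tau(C)$. Let $T$ be a small ball around $0$ in $\mathbb C\times\mathrm{Pol}_N$. For $\theta=(s,Q)\in T$ let $C_\theta=\{g_s+Q=0\}\cap U$.

Over a collar of $\partial U$ this family is smooth and topologically trivial. So the colouring of $C$ determines a colouring of every $C_\theta$ on the collar. If this colouring extends to $U$, the extension is unique up to a unique isomorphism. Indeed, by [GR] an extension defines a normal triple cover of $U$. Its algebra is locally free, so it is determined by its restriction to the collar, by Hartogs' theorem.

Let $\Lambda\subseteq T$ be the analytically constructible set where $C_\theta$ has exactly $\kappa$ singular points, all of them cusps. Let $\Lambda'\subseteq\Lambda$ be the subset where the colouring of the collar extends to a regular colouring. The pairs $(U,C_\theta)$ are locally topologically trivial along $\Lambda$. Hence $\Lambda'$ is a union of connected components of $\Lambda$.

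Fix a small $s\ne0$. By semicontinuity of $\tau$, Lemma 4.4 applies to $C_s$ with this $N$. It gives colourings of $C_{(s,Q_t)}$ near the singular points of $C_s$. Away from these points the colouring of $C_s$ is carried along by isotopy, and the pieces glue. So $(s,Q_t)\in\Lambda'$ for small $t\neq0$. The closure of $\Lambda'$ thus contains $(s,0)$ for all small $s\neq0$, and hence contains $0$.

By the curve selection lemma there is a holomorphic disc $\theta(t)$, with $\theta(0)=0$, which lies in $\Lambda'$ for $t\neq0$. By local triviality and uniqueness, the colourings of the $C_{\theta(t)}$ form a covering over the locus $t\ne0$. Its monodromy around the divisor $t=0$ is trivial, as one sees on the collar. It therefore extends across this divisor, and by uniqueness it restricts there to the colouring of $C$. $\square$

**Lemma 4.6.** *Let $\phi\colon(\mathbb C^2,p)\to(\mathbb C^2,q)$ be a finite map germ of degree $m$. Let $B$ be a regular coloured germ at $q$ such that $\phi^*B$ is reduced. Then $\phi^*B$ yields $m$ cusps if $q$ is a cusp of $B$, and $0$ cusps if $q$ is a smooth point.*

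*Proof.* Use $\phi+tv$ for a general vector $v$, and pull the colouring back. By generic transversality of translates, for small $t\ne0$ this map is transverse to the smooth part of $B$ and unramified over $q$. $\square$

We now introduce the curve from which everything is built. Let $\Gamma\subset\mathbb P^2$ be the smooth cubic
$$w^3+u^2w+v^3=0.$$
Let $(\alpha:\beta:\gamma)$ in the dual plane denote the line $\gamma w=\alpha u-\beta v$. The dual curve $B$ of $\Gamma$ is a sextic with nine cusps and no other singularity. The three points in which a line meets $\Gamma$ define a regular colouring of $B$. They also colour its affine cone $\widehat B\subset\mathbb C^3$.

For $m$ divisible by $6$, let $\Phi_m$ be the germ at the origin of $4\eta^m+27\xi^m=0$, coloured by
$$w^3+\eta^{m/3}w+\xi^{m/2}=0.$$
This cubic is irreducible and weighted homogeneous. So the local monodromy group of $\Phi_m$ is transitive, and therefore equal to $S_3$.

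**Lemma 4.7.**

1. *The restriction of $\widehat B$ to the plane $\gamma=0$ is $\Phi_6$, with $(\xi,\eta)=(\alpha,\beta)$. In particular no cusp of $B$ lies on $\gamma=0$.*
2. *The points $q=(0:0:1)$ and $q'=(i:0:1)$ are cusps of $B$. Near each of them the colouring is $w^3+aw+b=0$, where $a$ is a local equation of the line $\beta=0$. The function $b$ is a local equation of the line $\alpha=0$ at $q$, and of the line $\alpha=i\gamma$ at $q'$.*

*Proof.* When $\gamma=0$, the points of $\Gamma$ on the line are the points $(\beta:\alpha:w)$ with $w^3+\beta^2w+\alpha^3=0$. This proves (1).

Near $q$ put $\gamma=u=1$ and substitute $w=\alpha-\beta v$. The equation of $\Gamma$ becomes
$$(1-\beta^3)v^3+3\alpha\beta^2v^2-\beta(1+3\alpha^2)v+\alpha(1+\alpha^2)=0 .$$
Divide by $1-\beta^3$ to get $v^3+e_2v^2+e_1v+e_0$, and complete the cube. Then $a=e_1-e_2^2/3$ is $\beta$ times a unit, and $b=e_0-e_1e_2/3+2e_2^3/27$ is $\alpha$ times a unit.

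For $q'$, choose a linear change of $(u,w)$ which permutes the three roots of $w^3+u^2w$ and takes $w=0$ to $w=iu$. Combined with a rescaling of $v$, it preserves $\Gamma$. In the dual plane it preserves $\beta=0$ and takes $\alpha=0$ to $\alpha=i\gamma$. $\square$

Part (2) will be used as follows. Suppose a map germ pul]s $a$ and $b$ back to units times $\eta^{m/3}$ and $\xi^{m/2}$, where $\xi,\eta$ are local coordinates. Absorbing the units into the coordinates, we see that the pullback of $B$ is analytically isomorphic to $\Phi_m$ as a coloured germ.

**Proposition 4.8.** *The germ $\Phi_6$ yields $9$ cusps, and the germ $\Phi_{36}$ yields $342$ cusps.*

*Proof.* Pull $\widehat B$ back along $(\alpha,\beta,\gamma)=(\xi,\eta,t)$. By Lemma 4.7(1) this is a deformation of $\Phi_6$. For $t\neq0$ it is a copy of the affine part of $B$ rescaled by $t$, so all nine cusps tend to the origin.

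Now pull $\widehat B$ back along
$$(\alpha,\beta,\gamma)=\big((\xi^2-s^2)^3,\ (\eta^3-s^3)^2,\ s^6\big).$$
For $s=0$ we get $\Phi_{36}$. For $s\ne0$ we get a rescaled copy of the curve at $s=1$, so again all its singular points tend to the origin.

The curve at $s=1$ is reduced, because its leading form is. It is the pullback of the affine part of $B$ by a finite map of degree $36$. Over $q$ there are six points, each of type $\Phi_6$, and they yield $6\cdot9$ cusps. By Lemma 4.6 the remaining singular points yield $8\cdot36$ cusps. The total is $342$, and Lemma 4.5 applies. $\square$

For comparison, Lemma 4.6 alone gives only $6$ and $216$ cusps for these two germs.

*Proof of Theorem 4.3.* Choose a general cubic form $A$ and general quadratic forms $A_1,A_2$ on $\mathbb P^2$. Define a finite morphism $\phi$ from $\mathbb P^2$ to the dual plane by
$$\beta=A^{12},\qquad\alpha=A_1^{18},\qquad\alpha-i\gamma=A_2^{18}.$$
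It has degree $36^2=1296$.

Rescaling the three forms composes $\phi$ with an arbitrary element of a torus which has a dense orbit in the dual plane. Since $B$ meets this orbit, we may assume that $B$ is not contained in the branch locus of $\phi$. Then $C=\phi^*B$ is a reduced coloured curve of degree $216$.

The fibre over $q$ consists of the six transverse intersection points of $A=0$ and $A_1=0$. The same holds over $q'$, with $A_2$ in place of $A_1$. By Lemma 4.7(2), all twelve points are of type $\Phi_{36}$. In particular the monodromy group of $C$ is $S_3$.

Apply Proposition 4.8 at these twelve points and Lemma 4.6 at all the others. The singular points of $C$ yield
$$12\cdot342+7\cdot1296=13176$$
cusps. $\square$

## 5. The examples.

*Proof of Theorem A.* Let $C$ be the curve of Theorem 4.3, of degree $d=216$. Choose coordinates $(x:y:z)$ so that the line $z=0$ is transverse to $C$. Let $g$ be the affine equation of $C$, and let $N$ and $Q_t$ be given by Lemma 4.4. Define
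$$\Psi(x,y,z)=z^d\,\big(g+Q_{z^N}\big)\Big(\frac xz,\frac yz\Big).$$
The polynomial $Q_{z^N}$ has degree at most $N$, and its coefficients are divisible by $z^N$. So $\Psi$ is a convergent power series whose leading form is the equation of $C$.

Let $\mathcal B$ be the strict transform of $\{\Psi=0\}$ in the blow-up of $\mathbb C^3$ at the origin. Then $\mathcal B|_P=C$. At a smooth point of $C$, the surface $\mathcal B$ is smooth and transverse to $P$, so the colouring of $C$ extends uniquely to a neighbourhood.

Near a singular point of $C$ use the coordinates $(x/z,y/z,z)$. There $\mathcal B$ is the total space of the chosen deformation after the base change $t=z^N$, and so it carries a colouring which extends that of $C$. Away from the point itself, $\mathcal B$ is locally either smooth or the product of a disc and a cusp with monodromy $S_3$.

These local colourings glue to a colouring of $\mathcal B$ on a neighbourhood of $P$, with monodromy group $S_3$. We obtain an $S_3$-torsor on the complement of $\{\Psi=0\}$ in a small ball of $\mathbb C^3$, which remains connected when the ball shrinks. By [GR] it extends to a finite normal cover, with a single point over the origin. Let $R$ be the completed local ring at this point. It is an $S_3$-extension of $S=\mathbb C[[x,y,z]]$.

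Normalization commutes with completion, so we may read off the properties of $X$ from the analytic picture.

- The cover is unramified at the generic point of $P$ and connected over $P\setminus C$. Hence the Cartier divisor $D$ is integral.
- Both $X$ and $D$ are regular, except possibly over the singular points of $C$. Hence $(*)$ holds and $R$ has an isolated singularity.
- The curve $\Sigma$ is traced out by the cusps of the local deformations. It therefore meets $P$ with total multiplicity $\kappa=13176$.

Proposition 3.1 gives
$$K^2-8\chi(\mathcal O_D)=6-69984+70272=294>12 .$$
By Theorem 2.1, $R$ has no small Cohen–Macaulay module. $\square$

**Remark 5.1.** Let $k$ be an algebraically closed extension of $\mathbb C$. Condition $(*)$ and the numbers $d,\kappa$ are preserved by the base change $S\to k[[x,y,z]]$. So $R\otimes_Sk[[x,y,z]]$ has no small Cohen–Macaulay module either.

For Theorem B we use two known results. The first is that the field $E=\operatorname{Frac}\mathbb C[[x,y,z]]$ is large [Po]. The second is a theorem of Colliot-Thélène [CT, Theorem 1]: over a large field $E$ of characteristic zero, every torsor under a finite group $G$ is the fibre at $0$ of a geometrically connected $G$-torsor over an open neighbourhood of $0$ in $\mathbb A^1_E$.

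*Proof of Theorem B.* An element of order $3$ in $G$ is inverted by some element. Replacing the latter by an odd power, we may assume that it has order $2^m$. The two elements generate a subgroup
$$G_0\simeq S_3\times_{\mathbb Z/2}\mathbb Z/2^m .$$
Let $R$ and $\Psi$ be as above. The quadratic subfield of $\operatorname{Frac}R$ is $E(\sqrt\Psi)$. So the field $L=(\operatorname{Frac}R)(\Psi^{1/2^m})$ is Galois over $E$ with group $G_0$. Let $R_0\supseteq R$ be the integral closure of $S$ in $L$.

Choose a geometrically connected $G$-torsor $W$ over a neighbourhood of $0$ in $\operatorname{Spec}E[s]$, whose fibre at $0$ is induced from $\operatorname{Spec}L$. By étaleness, the inclusion of $\operatorname{Spec}L$ in this fibre extends to a $G_0$-equivariant map $\operatorname{Spec}L[[s]]\to W$.

This map is given by finitely many algebraic power series. By Eisenstein's theorem there is a nonzero $h\in S$ such that their $n$-th coefficients lie in $h^{-n-1}R_0$. After replacing the coordinate $s$ by $s/h$, the series lie in $R_0[[s]][1/h]$. The pullback of $W$ to $\operatorname{Frac}S[[s]]$ is then induced from the $G_0$-extension $\operatorname{Frac}R_0[[s]]$.

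Put $S_1=S[[u,v]]$, and map $E(s)$ to $\operatorname{Frac}S_1$ by $s\mapsto v/u$. The field $\operatorname{Frac}S_1$ embeds in $E(s)((u))$, in which $E(s)$ is algebraically closed. So $W$ stays connected over $\operatorname{Frac}S_1$, and it defines a $G$-extension $R_1$ of $S_1$.

Let $k$ be an algebraic closure of $\mathbb C((u))$. Consider the map
$$S_1\longrightarrow T=k[[x,y,z,s]],\qquad v\longmapsto us .$$
It is the completion at the prime $(x,y,z,v)$ followed by an extension of the coefficient field, so it is a regular homomorphism. Hence $R_1\otimes_{S_1}T$ is normal. By the description of $W$ over $\operatorname{Frac}S[[s]]$, it is a product of copies of $R_0\otimes_ST$.

Suppose that $R_1$ has a small Cohen–Macaulay module $M$. Then $M\otimes_{S_1}T$ is a nonzero free $T$-module. Its summand corresponding to some factor $R_0\otimes_ST$ is nonzero, and it is again free over $T$. Reducing this summand modulo $s$ gives a small Cohen–Macaulay module over $R\otimes_Sk[[x,y,z]]$. This contradicts Remark 5.1. $\square$
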